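\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\eps}{\epsilon}
\newcommand{\spn}{\operatorname{span}}
\newcommand{\rank}{\operatorname{rank}}
\newcommand{\sgn}{\operatorname{sgn}}
\newcommand{\re}{\operatorname{Re}}

\title{Sharp bounds on the singularity probability\\ of discrete random matrices with independent entries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Consider an $n$ by $n$ matrix $M_n$ with independent discrete entries in an integral domain of characteristic zero. The entries may have different distributions, and nothing is assumed about their values. Suppose that each entry agrees with an independent copy of itself with probability at most $\kappa<1$. We show that the probability that $M_n$ is singular is within $o(n\kappa^n)$ of the probability that two rows or two columns are linearly dependent.

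In particular, among complex matrices in which no entry takes any value with probability above $p$, the largest singularity probability is $n(n-1)p^{n-1}+o(np^n)$ if $1/p$ is an integer, and $(2+o(1))np^n$ otherwise. This replaces the bound $(p^{1/r}+o(1))^n$ of Bourgain, Vu and Wood by a sharp one and removes their other hypotheses.

For a class of integer matrices we make the error exponentially smaller. For random signs we obtain $n(n-1)2^{1-n}+O((1/2-c)^n)$. The best previous error term, due to Hu, Song and Wu, was $O(n^{1+\eps}2^{-n})$.

The proofs combine row swapping with a new elementary structure theorem, the Szemer\'edi--Trotter theorem, and a bound on torsion in random cokernels.
\end{abstract}

\section{Introduction}

How likely is an $n$ by $n$ matrix $M_n$ with independent discrete entries to be singular? The obvious cause of singularity is the event
\[
\cE:=\{\text{two rows or two columns of $M_n$ are linearly dependent}\},
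\]
which includes the presence of a zero row or column. We bound the contribution of all other causes under a single anticoncentration hypothesis. We begin with special cases and leave the general statements to Section~\ref{s:general}.

Most attention has gone to the matrix $M_{\pm1,n}$ of independent uniform signs. Koml\'os \cite{Kom} showed that it is singular with probability $o(1)$, and Kahn, Koml\'os and Szemer\'edi \cite{KKS} gave an exponential bound. The base of the exponential was lowered to $3/4$ by Tao and Vu \cite{TV}, to $1/\sqrt2$ by Bourgain, Vu and Wood \cite{BVW}, and to the optimal $1/2$ by Tikhomirov \cite{Tik}. Jain, Sah and Sawhney \cite{JSS} found the asymptotics for i.i.d.\ entries with any non-uniform distribution on a finite set of reals. Recently Hu, Song and Wu \cite{HSW} settled the uniform case, proving in particular that
\begin{equation}\label{e:hsw}
\Pr(M_{\pm1,n}\text{ is singular})=n(n-1)2^{1-n}+O_\eps(n^{1+\eps}2^{-n}).
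\end{equation}

These sharp results concern identically distributed real entries. The main theorem of \cite{BVW} allows different distributions. It gives the bound $(p^{1/r}+o(1))^n$ when the entries lie in a generalized arithmetic progression of bounded rank and size $n^{o(n)}$ and are \emph{$p$-bounded of exponent $r$}. The latter means that no value has probability above $p$, and that the $r$-th power of the characteristic function is dominated by the characteristic function of a suitable symmetric variable. For entries with $O(1)$ possible values, each of probability at most $p$, this yields $(\sqrt p+o(1))^n$. Later work on non-identical distributions \cite{LTV,HKS,Pol} gives exponential bounds with an unspecified base. We prove the optimal bound, keeping only the hypothesis on the largest atom.

\begin{corollary}\label{c:atoms}
Fix $0<p<1$. Let $P_n(p)$ be the supremum of $\Pr(M_n\text{ is singular})$ over all matrices with independent discrete complex entries $\alpha_{ij}$ such that $\max_x\Pr(\alpha_{ij}=x)\le p$. Then
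\[
P_n(p)=\begin{cases} n(n-1)p^{n-1}+o(np^n)&\text{if $1/p$ is an integer,}\\ 2np^n+o(np^n)&\text{otherwise.}\end{cases}
\]
The upper bounds hold in every integral domain of characteristic zero.
\end{corollary}

For $p=1/2$, this says that the sign matrix is asymptotically the one most likely to be singular. It also improves the error term in \eqref{e:hsw} to $o(n2^{-n})$. An arithmetic argument gives much more in this case.

\begin{corollary}\label{c:signs}
There is an absolute constant $c>0$ such that
\[
\Pr(M_{\pm1,n}\text{ is singular})=n(n-1)2^{1-n}+O\big((1/2-c)^n\big).
\]
\end{corollary}

The asymptotics of \cite{JSS,HSW} also extend to every discrete distribution, including complex and infinitely supported ones.

\begin{corollary}\label{c:iid}
If the entries of $M_n$ are independent copies of a fixed nonconstant discrete random variable in an integral domain of characteristic zero, then
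$\Pr(M_n\text{ is singular})=(1+o(1/n))\Pr(\cE)$.
\end{corollary}

Our framework comes from \cite{KKS,TV,BVW}: we sort hyperplanes by the probability that they contain a random row, swap rows, and separate exceptional hyperplanes from unexceptional ones. We also borrow two ideas from the geometric approach. From \cite{Tik} we take the idea of tracking the largest atom of a sum as terms are added, and from \cite{JSS} that of discarding atypical rows.

There are three further ingredients. The first is an elementary structure theorem that reaches the optimal exponential scale without nets, Fourier analysis or Freiman's theorem. The second handles the remaining hyperplanes: modulo the other rows, three rows of a singular matrix become collinear points in a projective plane, and the Szemer\'edi--Trotter theorem makes this rare. The third is that a dependency with large integer coefficients forces large torsion in the cokernel of $n-1$ of the rows. To exclude such torsion we build on Nguyen and Wood \cite{NW}.

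Section~\ref{s:general} states the general theorems, and Section~\ref{s:cor} derives the corollaries. After a reduction in Section~\ref{s:red}, we prove the main theorem in Section~\ref{s:main}, assuming the structure theorem, which is proved in Section~\ref{s:structure}. Section~\ref{s:integer} treats integer entries. The appendix contains four background lemmas.

\section{The general theorem}\label{s:general}

\begin{definition}
Let $0<\kappa<1$. A discrete random variable $\alpha$ is \emph{$\kappa$-diffuse} if $\sum_x\Pr(\alpha=x)^2\le\kappa$.
\end{definition}

A variable whose atoms are at most $p$ is $p$-diffuse, and a $\kappa$-diffuse variable has atoms at most $\sqrt\kappa$.

\begin{theorem}\label{t:main}
Fix $0<\kappa<1$. Let $M_n$ be an $n$ by $n$ matrix with independent $\kappa$-diffuse entries in an integral domain of characteristic zero. Then
\[
\Pr(M_n\text{ is singular})=\Pr(\cE)+o(n\kappa^n),
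\]
uniformly over the distributions of the entries.
\end{theorem}

\begin{theorem}\label{t:integer}
Fix $0<\kappa<1$ and $\gamma>0$. Suppose that the entries of $M_n$ are independent $\kappa$-diffuse integers in $[-n,n]$, and that each entry takes some two consecutive values with probability at least $\gamma$ each. Then, for some $c=c(\kappa,\gamma)\in(0,\kappa)$,
\[
\Pr(M_n\text{ is singular})=\Pr(\cE)+O\big((\kappa-c)^n\big).
\]
\end{theorem}

\begin{remark}
We do not know whether the error term of Theorem~\ref{t:integer} holds in the generality of Theorem~\ref{t:main}. For signs, the true second term should come from dependencies among four rows or columns, and have order $n^4(3/8)^n$; we do not reach this. Unlike \cite{Tik,JSS,HSW}, we do not estimate the least singular value.
\end{remark}

We record one estimate for later use. If $X,X'$ are independent vectors of length $n$ with independent $\kappa$-diffuse coordinates, then for each $j$,
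\begin{equation}\label{e:prop}
\Pr\big(\text{the $j$-th coordinate of $X$ is nonzero, and $X'=\lambda X$ for some $\lambda\neq0$}\big)\le\kappa^{n-1}.
\end{equation}
Indeed, the $j$-th coordinates determine $\lambda$, and each other coordinate then matches with probability at most $\kappa$ by Cauchy--Schwarz. It follows that
\begin{equation}\label{e:E}
\Pr(\cE)\le\Pr(\text{some row or column is zero})+n^3\kappa^{n-1}.
\end{equation}

\section{Some corollaries of Theorems~\ref{t:main} and \ref{t:integer}}\label{s:cor}

\subsection{Entries with bounded atoms}

\begin{proof}[Proof of Corollary~\ref{c:atoms}]
Let $q=\lfloor1/p\rfloor$, and let $X_1,\dots,X_n$ be the rows.

Suppose first that $p=1/q$. If two rows are dependent, then $X_1=0$ or $X_{i'}\in\spn(X_i)$ for some $i<i'$. By Lemma~\ref{l:odl}, this has probability at most $p^n+\binom n2p^{n-1}$. The same holds for columns, so Theorem~\ref{t:main} with $\kappa=p$ gives the upper bound. For the lower bound, let the entries be uniform on the $q$-th roots of unity. Each of the $n(n-1)$ pairs of rows or of columns is dependent with probability $p^{n-1}$, and any two of these events occur together with probability $O(p^{2n})$. Now apply Bonferroni's inequality.

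If $1/p$ is not an integer, then by convexity the entries are $\kappa$-diffuse with $\kappa=qp^2+(1-qp)^2<p$. Theorem~\ref{t:main} and \eqref{e:E} give the upper bound $2np^n+O(n^3\kappa^n)$. If every entry vanishes with probability $p$, then some row or column is zero with probability $2np^n-O(n^2p^{2n})$.
\end{proof}

\subsection{Identically distributed entries}

\begin{proof}[Proof of Corollary~\ref{c:signs}]
Change signs of rows and columns so that the first row and column consist of ones, and subtract the first row from the others. This shows that $M_{\pm1,n}$ has the same singularity probability as a uniform $N$ by $N$ matrix of zeros and ones, where $N=n-1$. For that matrix, $\cE$ is the union of $N(N+1)$ events: a zero row or column, or two equal rows or columns. Each has probability $2^{-N}$, and their pairwise intersections have probability $O(4^{-N})$. Apply Theorem~\ref{t:integer} with $\kappa=\gamma=1/2$.
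\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:iid}]
Let $\kappa$ be the probability that two entries are equal. Two given rows are equal with probability $\kappa^n$, and two such events occur together with probability at most $\kappa^{3n/2}$. Thus $\Pr(\cE)\ge(1-o(1))\binom n2\kappa^n$, and Theorem~\ref{t:main} applies.
\end{proof}

\subsection{Entries with symmetric distributions}

The next bound matches, for every $\mu$, the lower bounds in \cite[Figure~1]{BVW}. The upper bounds of \cite{BVW} did so for $\mu\le1/2$.

\begin{corollary}
Fix $0<\mu\le1$. If the entries of $M_n$ are independent symmetric discrete complex random variables, each vanishing with probability $1-\mu$, then
\[
\Pr(M_n\text{ is singular})\le2n(1-\mu)^n+O\Big(n^3\big(1-2\mu+\tfrac32\mu^2\big)^n\Big).
\]
\end{corollary}

\begin{proof}
Nonzero values have probability at most $\mu/2$, so we may take $\kappa=(1-\mu)^2+\mu^2/2$ in Theorem~\ref{t:main} and \eqref{e:E}.
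\end{proof}

\section{A reduction to finitely many complex values}\label{s:red}

It suffices to prove Theorem~\ref{t:main} when each entry has finite support. To see this, fix $n$. For an entry with infinite support, remove all but finitely many atoms and spread the removed mass evenly over finitely many new elements of the domain. With enough new elements, the entry remains $\kappa$-diffuse. The change in total variation can be made arbitrarily small.

Finitely many values generate a field of characteristic zero that embeds in $\C$, and the embedding preserves the vanishing of minors. From now on, all entries take finitely many complex values.

\section{Proof of the main theorem (Theorem~\ref{t:main})}\label{s:main}

Throughout, $n$ is large and $\eps>0$ is a constant that is small in terms of $\kappa$. Implied constants may depend on $\kappa$, and a subscript indicates dependence on $\eps$. We write $x\cdot v=\sum x_jv_j$, and $W\perp v$ if $x\cdot v=0$ for all $x\in W$. The restriction of $x$ to $J\subset[n]$ is $x_J$. We regard $\C^J$ as a subspace of $\C^n$.

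\subsection{Definitions and preliminaries}

Put $\beta=(1-\sqrt\kappa)/2$, fix an integer $L\ge\max(4/\eps,1/\beta)$, and let $\delta>0$ be small in terms of $\kappa$ and $\eps$. Let $X=(\alpha_1,\dots,\alpha_n)$ have independent $\kappa$-diffuse coordinates, and set $w_j(x)=\Pr(\alpha_j=x)+1/L$.

\begin{definition}[light vectors]
A vector $x\in\C^J$ is \emph{light} (for $X$) if
\[
\prod_{j\in T}w_j(x_j)\le(\kappa+\eps/2)^n\qquad\text{for all $T\subset J$ with $|T|\ge(1-4\delta)n$.}
\]
For $v\in\C^n$, put $Q_X(v,J)=\max_t\Pr(X_J\text{ is light and }X_J\cdot v_J=t)$ and $Q_X(v)=Q_X(v,[n])$. For a random matrix with rows $X_i$, put $\rho(v)=\max_iQ_{X_i}(v)$.
\end{definition}

A row of a matrix is called light if it is light for its own distribution. Restrictions of light vectors are light. Since $\E w_j(\alpha_j)\le\kappa+\eps/4$, Markov's inequality gives
\begin{equation}\label{e:light}
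\Pr(X\text{ is not light})\le\sum_{k\le4\delta n}\binom nk\frac{(\kappa+\eps/4)^{(1-4\delta)n}}{(\kappa+\eps/2)^n}\le e^{-c_\eps n}
\end{equation}
for some $c_\eps>0$, provided $\delta$ is small enough. This fixes $\delta$.

\begin{definition}[covers]
A \emph{cover} of a set $\mathcal V\subset\C^n$ is a finitely supported nonnegative function $f$ on the linear subspaces of $\C^n$ such that $\sum_{W\perp v}f(W)\ge1$ for all $v\in\mathcal V$. Its \emph{$\rho$-cost} is $\sum_Wf(W)\rho^{\dim W}$.
\end{definition}

\begin{theorem}[Structure Theorem]\label{t:structure}
For every $A>0$ there is $\rho_0=\rho_0(\kappa,\eps,A)\in(0,1/2)$ such that, for large $n$ and $(\kappa+\eps)^n\le\rho\le\rho_0$, the set $\{v:Q_X(v)\ge\rho\}$ has a cover of $\rho$-cost at most $e^{-An}$.
\end{theorem}

Informally, a concentrated vector satisfies many linear relations that are cheaper to specify than the same number of random rows orthogonal to it.

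\subsection{Vectors in the kernel}

In this subsection $M$ is an $N$ by $n$ matrix with independent $\kappa$-diffuse entries and rows $X_1,\dots,X_N$, where $N\in\{n,n+1\}$.

Let $\kappa_1\in(\kappa^2,\kappa)$ be the constant of Lemma~\ref{l:three}, and fix $\kappa_2\in(\kappa_1,\kappa)$. Choose $\sigma=\sigma(\kappa)>0$ so small that, for large $n$,
\begin{equation}\label{e:sigma}
\sum_{3\le k\le\sigma n}\binom nk\binom N{k-1}\kappa_1^{N-k+1}\le\kappa_2^n
\qquad\text{and}\qquad
n\binom n{\lfloor\sigma n\rfloor}\kappa^{(n-2-\sigma n)/2}\le\kappa^{n/4}.
\end{equation}

\begin{lemma}[Sparse vectors]\label{l:sparse}
With probability at least $1-\kappa_2^n$, no minimal dependent set of columns of $M$ has size in $[3,\sigma n]$.
\end{lemma}

\begin{proof}
This is Koml\'os's argument (see \cite[Section~3.1]{KKS}). If $k$ columns form a minimal dependent set, then some $k-1$ rows determine the dependency, and all its coefficients are nonzero. By Lemma~\ref{l:three}, each other row satisfies it with probability at most $\kappa_1$. Now use \eqref{e:sigma}.
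\end{proof}

\begin{lemma}[Medium concentration]\label{l:swap}
There are $K_1,\rho_0>0$, depending on $\kappa$ and $\eps$, such that with probability $1-O_\eps(\kappa^{2n})$ at most $K_1$ rows are not light, and no nonzero $v\in\ker M$ satisfies $(\kappa+\eps)^n\le\rho(v)\le\rho_0$.
\end{lemma}

\begin{proof}
By \eqref{e:light}, the first assertion holds for a large integer $K_1$. Let $A$ be large in terms of $K_1$ and $\kappa$, and take $\rho_0$ from Theorem~\ref{t:structure}. Fix a row index $i_0$ and a number $\rho=2^j(\kappa+\eps)^n\le\rho_0$ with $j\ge0$. Let
\[
\mathcal V=\{v\ne0:\ Q_{X_{i_0}}(v)\ge\rho\text{ and }\rho(v)\le2\rho\},
\]
and let $f$ be a cover of $\mathcal V$ with $\rho$-cost at most $e^{-An}$. For a subspace $W$ of dimension $d$, let $F_W$ be the event that at most $K_1$ rows are not light and some $v\in\mathcal V\cap\ker M$ has $W\perp v$.

On $F_W$, the space $U$ spanned by $W$ and all the rows is orthogonal to such a $v$. It is therefore spanned by $W$ and a set $S$ of at most $n-1-d$ rows, and it satisfies
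\begin{equation}\label{e:U}
\Pr(X_i\text{ is light and lies in }U)\le2\rho\quad\text{for all }i,
\end{equation}
where $U$ is regarded as fixed. At least $d-K_1$ rows outside $S$ are light and lie in $U$. There are at most $4^N$ choices for the indices of $S$ and of these rows. The rows in $S$ determine $U$, and hence whether \eqref{e:U} holds. Conditioning on them gives
\[
\Pr(F_W)\le4^N(2\rho)^{d-K_1}\le4^N2^n\kappa^{-K_1n}\rho^d .
\]
Thus the probability that at most $K_1$ rows are not light and $\ker M$ meets $\mathcal V$ is at most
\[
\sum_Wf(W)\Pr(F_W)\le4^N2^n\kappa^{-K_1n}e^{-An}.
\]
Sum over the $O(n^2)$ choices of $i_0$ and $\rho$.
\end{proof}

\begin{proposition}\label{p:kernel}
Outside an event of probability $O_\eps(\kappa_2^n)$, the following hold.
\begin{enumerate}
\item[(a)] At most $K_1$ rows are not light.
\item[(b)] If no two columns are dependent, then every nonzero $v\in\ker M$ has more than $\sigma n$ nonzero coordinates, and $\rho(v)\le(\kappa+\eps)^n$.
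\item[(c)] If no two columns are dependent and every $\lfloor\sigma n\rfloor$ rows are linearly independent, then $\rank M\ge N-1$.
\end{enumerate}
\end{proposition}

\begin{proof}
By Lemma~\ref{l:infl}, a vector with more than $\sigma n$ nonzero coordinates has $\rho(v)=O(n^{-1/2})\le\rho_0$. So (a) and (b) follow from Lemmas~\ref{l:sparse} and~\ref{l:swap}.

Suppose that (a) and (b) hold and (c) fails, with $\rank M=N-k$ and $k\ge2$. The rows that are not light are linearly independent, so we may extend them to a basis of the row space consisting of rows. The other $k$ rows are light and lie in the span of this basis. That span is orthogonal to a vector $v$ with $\rho(v)\le(\kappa+\eps)^n$. Conditioning on the basis, we bound the probability by $\sum_{k\ge2}\binom Nk(\kappa+\eps)^{kn}$. This is $O(\kappa_2^n)$ for small $\eps$, since $\kappa^2<\kappa_2$.
\end{proof}

\subsection{Hyperplanes of small probability}\label{ss:three}

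We return to the square matrix $M_n$. Call $x$ \emph{thin} for the row $X_i$ if
\[
\Pr(X_i=\lambda x\text{ for some }\lambda\ne0)\le C_0\kappa^n,
\]
where $C_0\ge1$ is a constant. The first $k$ coordinates of $X_i$ all vanish with probability at most $\kappa^{k/2}$. So by \eqref{e:prop} and Markov's inequality, $X_i$ fails to be thin with probability at most $\kappa^{k/2}+k/(\kappa C_0)$. Choosing $k$ and then $C_0$ in terms of $\kappa$, we can make this a constant $\tau$ with $2\tau^{\sigma/3}\le\kappa_2$. Then at most $\sigma n/3$ rows fail to be thin, except with probability $\kappa_2^n$.

For a set $T$ of three row indices, let $H_T$ be the event that
\begin{itemize}
\item $M_n$ has rank $n-1$, and its right kernel is spanned by a vector $v$ with $\rho(v)\le(\kappa+\eps)^n$;
\item the linear relation among the rows has a nonzero coefficient at each index in $T$; and
\item the rows indexed by $T$ are light and thin.
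\end{itemize}
Apply Proposition~\ref{p:kernel} to $M_n$ and to its transpose. Outside an event of probability $O_\eps(\kappa_2^n)$, if $M_n$ is singular and $\cE$ fails, then $H_T$ holds for every triple $T$ in some set of at least $\sigma n/2$ indices. Averaging over $T$, in the manner of \cite{RV}, gives
\begin{equation}\label{e:avg}
\Pr(M_n\text{ is singular, $\cE$ fails})\le O(1)\max_T\Pr(H_T)+O_\eps(\kappa_2^n).
\end{equation}
Since $\eps$ is arbitrarily small, Theorem~\ref{t:main} follows from the next proposition.

\begin{proposition}
For large $n$ we have $\Pr(H_T)=O(\eps n\kappa^n)$, with an implied constant that depends only on $\kappa$.
\end{proposition}

\begin{proof}
Say $T=\{1,2,3\}$, and put $W=\spn(X_4,\dots,X_n)$. On $H_T$, deleting any one of the first three rows leaves a linearly independent set. Hence $\C^n/W$ has dimension three, and $X_1,X_2,X_3$ give three distinct collinear points in its projective plane.

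Given $X_4,\dots,X_n$ with $\dim W=n-3$, let $\nu_i(z)$ be the probability that $X_i$ is light, thin and not in $W$, and projects to the point $z$. Call $z$ \emph{crowded} for $i$ if $\nu_i(z)>2C_0\kappa^n$.

\medskip\noindent\emph{Crowded points.}
Let $B_1$ be the event that $X_1,X_4,\dots,X_n$ are linearly independent, $X_1$ is thin, and $X_1$ projects to a point that is crowded for $1$. Let $G$ be the event that every $\lfloor\sigma n\rfloor$ columns of the matrix formed by these $n-2$ rows are linearly independent. By Lemma~\ref{l:odl} and \eqref{e:sigma}, $G$ fails with probability at most $\kappa^{n/4}$.

Let $X_1'$ be an independent copy of $X_1$. On $B_1$, with conditional probability at least $\kappa^n$,
\begin{equation}\label{e:extra}
X_1'\in\spn(X_1,W)\setminus\big(W\cup\spn(X_1)\big).
\end{equation}
Suppose that $B_1$, $G$ and \eqref{e:extra} all hold, and consider the $n$ by $n-1$ matrix with columns $X_1',X_1,X_4,\dots,X_n$. No two of its columns are dependent, every $\lfloor\sigma n\rfloor$ of its rows are linearly independent, and its rank is $n-2$. By Proposition~\ref{p:kernel}(c), this has probability $O_\eps(\kappa_2^n)$. Therefore
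\[
\Pr(B_1)\le\kappa^{n/4}+O_\eps\big((\kappa_2/\kappa)^n\big).
\]
The rows other than $X_3$ determine $B_1$, and on $H_T$ they determine $v$ up to a scalar. Exposing $X_3$ last, we get $\Pr(H_T\cap B_1)\le\Pr(B_1)(\kappa+\eps)^n$. This is $o(\kappa^n)$ when $\eps$ is small in terms of $\kappa$. The same argument applies to rows $2$ and $3$.

\medskip\noindent\emph{Uncrowded points.}
Condition on $X_4,\dots,X_n$. Remove from each $\nu_i$ the points crowded for $i$, and let $\nu$ be the sum of the three resulting measures. It has total mass at most $3$ and atoms at most $6C_0\kappa^n$. On $H_T$, the line through our three points is the image of the hyperplane orthogonal to $v$, so it has $\nu$-mass at most $3(\kappa+\eps)^n$. By Lemma~\ref{l:st}, the remaining part of $H_T$ has probability
\[
O\Big(\kappa^n\big(1+n\log(1+\eps/\kappa)\big)+(\kappa+\eps)^{2n}\Big)=O(\eps n\kappa^n).\qedhere
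\]
\end{proof}

\section{Proof of the Structure Theorem (Theorem~\ref{t:structure})}\label{s:structure}

Constants in this section may depend on $\kappa,\eps$ and $A$.

\subsection{A conditioning argument}

We first bound the number of values of each coordinate; compare \cite[Section~3.3]{BVW}. Let $F_j$ be a step function on $[0,1)$ that takes each value $x$ on an interval of length $\Pr(\alpha_j=x)$. We may write $\alpha_j=F_j((k_j+u_j)/L)$, where the $k_j$ are uniform on $\{0,\dots,L-1\}$, the $u_j$ are uniform on $[0,1)$, and all are independent. Given $u=(u_j)$, the coordinates remain independent, and
\begin{equation}\label{e:nice}
\frac1L\le\Pr(\alpha_j=x)\le w_j(x)\le1-\beta\qquad\text{for every possible value $x$ of $\alpha_j$.}
\end{equation}
Here the probability is conditional on $u$, but we keep the original weights $w_j$ and the original notion of lightness. Only finitely many conditional distributions occur.

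If $Q_X(v)\ge\rho$, then with probability at least $\rho/2$ over $u$ the conditional value of $Q_X(v)$ is at least $\rho/2$. So if $f_u$ is a cover for the conditional distribution at level $\rho/2$, then $(2/\rho)\E f_u$ is a cover for $X$ at level $\rho$. Its $\rho$-cost is at most $2^{n+1}\kappa^{-n}$ times the largest $(\rho/2)$-cost of the $f_u$.

Since $A$ is arbitrary, it suffices to prove the theorem under \eqref{e:nice}, in the range $\frac12(\kappa+\eps)^n\le\rho\le\rho_0$. We assume this from now on. Note that $\rho\ge\kappa^n$, and that $X$ takes at most $L^n$ values.

Write $Q(v,J)=Q_X(v,J)$, and put $h=\lfloor\delta n\rfloor$. Conditioning on the coordinates outside $J$ shows that $Q(v,J)\ge Q_X(v)$. Let $K$ be a large constant.

\begin{definition}
A vector $v$ with $Q_X(v)\ge\rho$ is \emph{unexceptional} if $Q(v,J)\ge K\rho$ for some $J$ with $|J|\ge(1-3\delta)n$. Otherwise it is \emph{exceptional}.
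\end{definition}

We will cover each class at cost at most $e^{-An}/2$.

\subsection{The unexceptional case}

Let $|J|\ge(1-3\delta)n$, and let $U\subset\C^J$ be an affine subspace of dimension at most $h$. A point of $U$ is determined by some fixed set of at most $h$ coordinates. At least $(1-4\delta)n$ coordinates remain, so \eqref{e:nice} and the definition of lightness give
\[
\Pr(X_J\text{ is light and lies in }U)\le(\kappa+\eps/2)^n\le\rho/2 .
\]
Let $Z_0,\dots,Z_h$ be independent copies of $X_J$, and let $W_J=\spn(Z_1-Z_0,\dots,Z_h-Z_0)$. Suppose that $Q(v,J)\ge K\rho$. Exposing the $Z_i$ in turn, we find that with probability at least $(K\rho/2)^{h+1}$ they are affinely independent and all give the same value of $Z_i\cdot v_J$. In that case $\dim W_J=h$ and $W_J\perp v$. Hence
\[
f(W)=(K\rho/2)^{-h-1}\sum_J\Pr(W_J=W)\qquad(\dim W=h)
\]
defines a cover of the unexceptional vectors. Its cost is at most $2^n\kappa^{-n}(2/K)^{h+1}$, which is at most $e^{-An}/2$ for large $K$. This fixes $K$.

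\subsection{The exceptional case}

Put $I=\{1,\dots,h\}$ and $J=[n]\setminus I$. Let $D=1+\lceil8KL/\delta^2\rceil$ and $d=|J|-D$. We first find $d$ relations supported on $J$, at a cost of $O(1/\rho)$ each. We then find linearly many further relations, each much cheaper.

\begin{lemma}\label{l:rank}
Let $Z_0,\dots,Z_d$ be independent copies of $X_J$, and let $W_1=\spn(Z_1-Z_0,\dots,Z_d-Z_0)$. For every exceptional $v$,
\[
\Pr(\dim W_1=d\text{ and }W_1\perp v)\ge(\rho/2)^{d+1}.
\]
\end{lemma}

\begin{proof}
Choose $t$ so that the set $B$ of light vectors $x\in\C^J$ with $x\cdot v_J=t$ has $\Pr(X_J\in B)\ge\rho$. We claim that any affine subspace $U$ with $\Pr(X_J\in B\cap U)\ge\rho/2$ has dimension at least $d$. The lemma then follows by exposing the $Z_i$ in turn.

Let $g$ be the indicator of $X_J\in B\cap U$, divided by its mean. Partition $J$ into at most $2/\delta$ blocks of size at most $h$. If $S$ is a union of at most two blocks, then because $v$ is exceptional,
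\[
g_S:=\E(g\mid X_S)\le\frac{Q(v,J\setminus S)}{\rho/2}\le2K .
\]
Since $\E g_S=1$, we have $\E g_S^2\le2K$.

Let $\zeta_j=(\alpha_j-\E\alpha_j)/(\E|\alpha_j-\E\alpha_j|^2)^{1/2}$. By \eqref{e:nice}, this is well defined and $|\zeta_j|^2\le L$. Consider the Hermitian matrix $\Sigma=(\E\,g\zeta_j\overline{\zeta_k})_{j,k\in J}$. The functions $\zeta_j\overline{\zeta_k}$ ($j<k$) and $|\zeta_j|^2-1$ are pairwise orthogonal. The former have norm $1$, and the latter have norm at most $\sqrt L$. Bessel's inequality for $g_S$ gives
\[
\sum_{j,k\in S,\ j<k}|\Sigma_{jk}|^2+\frac1L\sum_{j\in S}|\Sigma_{jj}-1|^2\le2K .
\]
Summing over pairs of blocks, we obtain $\|\Sigma-\mathrm{Id}\|_{\mathrm{HS}}^2\le8KL/\delta^2\le D-1$. So $\Sigma$ has at most $D-1$ zero eigenvalues.

On the other hand, where $g\neq0$ the vector $(\zeta_j)$ lies in a fixed affine subspace of dimension $\dim U$. Hence $\rank\Sigma\le\dim U+1$, and so $\dim U\ge|J|-D$.
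\end{proof}

\begin{lemma}\label{l:list}
Put $m=\lceil\beta h/(4K)\rceil$ and $\Delta=8K/(\beta\rho\sqrt h)$. There is a constant $C$, independent of $\rho$, with the following property. For each $d$-dimensional $W_1\subset\C^J$ there is a list of at most $C^n(2\Delta+1)^m$ subspaces of dimension $d+m-1$ such that every exceptional $v$ with $W_1\perp v$ is orthogonal to a member of the list.
\end{lemma}

\begin{proof}
Multiply $v$ by a generic scalar, so that distinct possible values of $X_J\cdot v_J$ have distinct real parts. The \emph{type} of $v$ is the family of signs of $\re((x-x')\cdot v_J)$, where $x$ and $x'$ run over the support of $X_J$. The vector $v_J$ lies in a space of real dimension $2D$ determined by $W_1$. Any $k$ linear forms on $\mathbb R^{2D}$ have at most $(2k+1)^{2D}$ sign patterns. So there are at most $(2L^{2n}+1)^{2D}$ types.

The type determines the level sets of $x\mapsto x\cdot v_J$ on the support of $X_J$, and their order by real part. Call a level set \emph{heavy} if $X_J$ is light and lies in it with probability at least $\rho/2$. There are at most $2/\rho$ heavy level sets. Choose representatives $x_1,x_2,\dots$ for them, in increasing order, by a rule that depends only on the type.

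Fix $t$ with $\Pr(X\text{ is light and }X\cdot v=t)\ge\rho$. For $y\in\C^I$, put
\[
R(y)=\#\{i:\re(x_i\cdot v_J)\le\re(t-y\cdot v_I)\}.
\]
Call $y$ \emph{good} if $x_i\cdot v_J+y\cdot v_I=t$ for some $i$. In that case $i=R(y)$. Conditioning on $X_I$ and using $Q(v,J)<K\rho$, we get $\rho\le\rho/2+K\rho\Pr(X_I\text{ is good})$. Thus $X_I$ is good with probability at least $1/(2K)$.

Now let $y=X_I$, and obtain $y^{(j)}$ from $y$ by resampling the $j$-th coordinate. By \eqref{e:nice},
\[
\Pr(y^{(j)}\text{ is good and }y^{(j)}\ne y)\ge\frac\beta{2K}.
\]
The function $R$ is a monotone function of $\re(y\cdot v_I)$ with values in $[0,2/\rho]$. By Lemma~\ref{l:infl} and Markov's inequality,
\[
\sum_{j\in I}\Pr\big(|R(y^{(j)})-R(y)|>\Delta\big)\le\frac{2\sqrt h}{\rho\Delta}=\frac{\beta h}{4K}.
\]
Hence in some outcome there are $m$ indices $j$ for which $y^{(j)}$ is good, $y^{(j)}\ne y$, and $|R(y^{(j)})-R(y)|\le\Delta$.

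For these $j$, the vectors $z_j=(y^{(j)},x_{R(y^{(j)})})$ satisfy $z_j\cdot v=t$. Their restrictions to $I$ are affinely independent, because they differ from $y$ in distinct single coordinates. So $W_1$ and the differences of the $z_j$ span a space $W\perp v$ of dimension $d+m-1$.

Given $W_1$, the space $W$ is determined by the following data:
\begin{itemize}
\item the type, with at most $(2L^{2n}+1)^{2D}$ choices;
\item $y$, the $m$ indices and the resampled values, with at most $L^h(L+1)^h$ choices;
\item $R(y)$, with at most $2\kappa^{-n}+1$ choices; and
\item the $m$ integers $R(y^{(j)})-R(y)$, with at most $(2\Delta+1)^m$ choices.
\end{itemize}
This proves the lemma.
\end{proof}

Let $W_1$ be random as in Lemma~\ref{l:rank}, and define
\[
f(W)=(2/\rho)^{d+1}\Pr(\dim W_1=d\text{ and $W$ is on the list of }W_1).
\]
By the two lemmas, $f$ covers the exceptional vectors. Its cost is at most
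\[
(2/\rho)^{d+1}C^n(2\Delta+1)^m\rho^{d+m-1}\le\big(2C\kappa^{-2}\big)^n\Big(\rho_0+\frac{16K}{\beta\sqrt h}\Big)^m .
\]
Since $m$ is at least a constant times $n$, this is at most $e^{-An}/2$ when $\rho_0$ is small and $n$ is large. The Structure Theorem follows.\qed

\section{A refinement: matrices with integer entries}\label{s:integer}

Fix $\gamma>0$. Let $Y_1,\dots,Y_{N+1}\in\Z^N$ be the columns of a matrix with independent entries in $[-N-1,N+1]$. Suppose that each entry takes some two consecutive values with probability at least $\gamma$ each. Put
\[
\Gamma=\{\theta\in(\Q/\Z)^N:\ \theta\cdot Y_j=0\text{ for all }j\}.
\]

\begin{proposition}[Torsion estimate]\label{p:torsion}
For each $a>0$ there is $c=c(a,\gamma)>0$ such that, for large $N$, the group $\Gamma$ has an element of order at least $e^{aN}$ with probability at most $e^{-cN}$.
\end{proposition}

\begin{proof}[Proof of Theorem~\ref{t:integer}]
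Apply Proposition~\ref{p:kernel} to $M_n$ and its transpose, discarding events of probability $O_\eps(\kappa_2^n)$. If $M_n$ is singular and $\cE$ fails, then $M_n$ has rank $n-1$, and its right kernel vector $v$ has $\rho(v)\le(\kappa+\eps)^n$. Let $u$ be a primitive integer vector with $\sum u_iX_i=0$. Then $Q_Y(u)\le(\kappa+\eps)^n$ for the distribution $Y$ of any column.

Let $H$ be the maximum of $|u_i|$ over the light rows $X_i$. At most $K_1$ rows are not light, so $Y\cdot u$ has at most $(2n+1)^{K_1}(2n^2H+1)$ possible values. Since $Y$ is light with probability at least $1/2$, it follows that $H\ge e^{an}$. Here $a>0$ depends only on $\kappa$, provided that $\eps\le(1-\kappa)/2$.

Choose a light row $X_i$ with $|u_i|=H$. The vector $(u_k/u_i)_{k\ne i}$ has order $H$ modulo $1$. It belongs to the group $\Gamma$ of the matrix obtained by deleting $X_i$, with $N=n-1$. For each fixed $i$, that group has an element of such large order with probability at most $e^{-cN}$. The remaining rows determine $v$ up to a scalar. Given them, $X_i$ is light and orthogonal to $v$ with probability at most $\rho(v)$. Hence
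\[
\Pr(M_n\text{ is singular, $\cE$ fails})\le O_\eps(\kappa_2^n)+ne^{-c(n-1)}(\kappa+\eps)^n.
\]
As $c$ does not depend on $\eps$, a small enough $\eps$ proves the theorem.
\end{proof}

The rest of this section proves Proposition~\ref{p:torsion}. To treat all primes at once, we use the ``watch list'' idea of Nguyen and Wood \cite{NW}, in the following form.
\begin{quote}
$(*)$\quad Suppose that some vectors of length at most $N$, with integer entries in $[-N-1,N+1]$, are linearly independent over $\Q$. Then they are dependent modulo at most $N^2$ primes.
\end{quote}
Indeed, each such prime divides a fixed nonzero minor, of absolute value at most $N!(N+1)^N$.

\subsection{Hal\'asz-type arguments}

Modulo any prime, each entry has atoms at most $1-\gamma$. By Corollary~\ref{c:atoms}, the $Y_j$ span $\Q^N$ except with exponentially small probability.

Call $\theta$ \emph{dense} if each nonzero multiple of $\theta$ has at least $\eta N$ nonzero coordinates, where $\eta=\eta(\gamma)\in(0,1)$ is small.

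\begin{lemma}\label{l:dense}
Except with exponentially small probability, every element of $\Gamma$ is dense.
\end{lemma}

\begin{proof}
Otherwise, by passing to a multiple of prime order, we find $k=\lceil\eta N\rceil$ rows that are dependent modulo some prime $\ell$. Fix these rows, and split the columns into two sets of size between $N/2$ and $N$. By Lemma~\ref{l:odl}, the rows restricted to the first set are independent over $\Q$ except with probability $k(1-\gamma)^{N/2-k}$. In that case $(*)$ leaves at most $N^2$ choices for $\ell$. For each of them, the rows restricted to the second set are dependent modulo $\ell$ with probability at most $k(1-\gamma)^{N/2-k}$. Sum over the $\binom Nk$ sets of rows.
\end{proof}

Put $k=10^5$ and $\mu=\gamma/(4k^2)$. Decreasing $a$ if necessary, assume that $a\le\mu\eta/40$. Let $Z\in\Z^N$ have independent coordinates, equal to $0$ with probability $1-\mu$ and to $\pm1$ with probability $\mu/2$ each. Write
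\[
s(\theta)=\sum_i\sin^2(\pi\theta_i),\qquad q(\theta)=\max_j\Pr(\theta\cdot Y_j=0),\qquad e(x)=\exp(2\pi ix).
\]
An entry $\alpha$ satisfies $|\E e(\alpha x)|\le1-2\gamma+2\gamma|\cos\pi x|\le1-\gamma\sin^2\pi x$, while a coordinate of $Z$ has characteristic function $1-2\mu\sin^2\pi x$. Therefore
\begin{equation}\label{e:char}
|\E e(\theta\cdot Y_j)|\le e^{-\gamma s(\theta)},\qquad e^{-4\mu s(\theta)}\le\E e(\theta\cdot Z)\le e^{-2\mu s(\theta)}.
\end{equation}
If $\theta$ has order $m$, then $\Pr(\theta\cdot Y=0)=\frac1m\sum_{\xi\in\langle\theta\rangle}\E e(\xi\cdot Y)$ for any random $Y\in\Z^N$.

Call $\theta$ \emph{spread} if $s(\xi)\ge N/20$ for every nonzero $\xi\in\langle\theta\rangle$; in particular, $0$ is spread. If $\theta$ is spread and has order $m\le e^{2aN}$, then by \eqref{e:char},
\begin{equation}\label{e:spread}
\max\big(q(\theta),\Pr(\theta\cdot Z=0)\big)\le\frac1m+e^{-\mu N/10}\le\frac{1+1/N}m .
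\end{equation}
Call $\theta$ of order $m$ \emph{rich} if $q(\theta)\ge\max(1.1/m,\,e^{-2aN})$.

\begin{lemma}[cf.\ \cite{Hal,KKS}]\label{l:halasz}
If $\theta$ is dense and rich, then $\Pr(\theta\cdot Z=0)\ge k\,q(\theta)/12$.
\end{lemma}

\begin{proof}
Let $m$ be the order of $\theta$, and put $H_t=\{\xi\in\langle\theta\rangle:s(\xi)\le t\}$. Since $\sqrt s$ is subadditive, the $j$-fold sumset $jH_t$ lies in $H_{k^2t}$ for $j\le k$. By density, the average of $s$ over any nontrivial subgroup of $\langle\theta\rangle$ is at least $\eta N/2$. So if $k^2t<\eta N/2$, the sets $jH_t$ contain no nontrivial subgroup. As they contain $0$, they have trivial stabilizers.

Kneser's theorem \cite[Theorem~5.5]{TVbook} gives $|A+B|\ge|A|+|B|-1$ whenever $A+B$ has trivial stabilizer. Hence $|H_t|-1\le|H_{k^2t}|/k$ for these $t$, and
\[
\sum_{\xi\in\langle\theta\rangle\setminus\{0\}}e^{-\gamma s(\xi)}=\int_0^\infty\gamma e^{-\gamma t}(|H_t|-1)\,dt\le\frac1k\sum_{\xi\in\langle\theta\rangle}e^{-4\mu s(\xi)}+me^{-2\mu\eta N}.
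\]
By \eqref{e:char}, $q(\theta)\le1/m+\Pr(\theta\cdot Z=0)/k+e^{-2\mu\eta N}$. Richness gives $q(\theta)-1/m\ge q(\theta)/11$ and $e^{-2\mu\eta N}=o(q(\theta))$, and the lemma follows.
\end{proof}

\subsection{Swapping, one prime at a time}

\begin{lemma}\label{l:lift}
The following event has probability at most $e^{-N}$: the $Y_j$ span $\Q^N$, and $\Gamma$ contains a dense rich element $\theta$ of order $\ell m$, where $\ell$ is prime, $m\le e^{2aN}$, and $\ell\theta$ is spread.
\end{lemma}

\begin{proof}
Fix a spread $\theta'$ of order $m\le e^{2aN}$ and a number $\rho=2^je^{-2aN}\le1$ with $j\ge0$. Let $B$ be the event of the lemma, restricted to those $\ell,\theta$ with $\ell\theta=\theta'$ and $\rho\le q(\theta)<2\rho$. Put $\Lambda=\{y\in\Z^N:\theta'\cdot y=0\}$. For such $\theta$, the lattice $\Lambda_\theta=\{y:\theta\cdot y=0\}$ has index $\ell$ in $\Lambda$, so it gives a hyperplane in $\Lambda/\ell\Lambda\cong\mathbb F_\ell^N$. By \eqref{e:spread}, we may assume that $\rho\le2/m$.

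Let $d=\lfloor N/2\rfloor$, and take copies $Z_1,\dots,Z_d$ of $Z$, independent of each other and of the $Y_j$. Let $F$ be the event that $B$ holds with some $\ell,\theta$ for which the $Z_i$ lie in $\Lambda_\theta$ and are linearly independent modulo $\ell$. By Lemmas~\ref{l:halasz} and~\ref{l:odl},
\[
\Pr(F)\ge\Pr(B)\big(k\rho/12-(1-\mu)^{N/2}\big)^d\ge\Pr(B)(k\rho/24)^d .
\]

On $F$, the $Z_i$ are also linearly independent in $\Lambda/\ell\Lambda$. Extend them by columns $Y_j$, $j\in S$, to a basis of the subspace spanned there by all the $Z_i$ and $Y_j$. Then $|S|\le N-1-d$. This basis is linearly independent over $\Q$, and some column $Y_{j_0}$ lies outside its rational span. Adding $Y_{j_0}$ gives a set that is independent over $\Q$ but dependent modulo $\ell$.

Fix $S$ and $j_0$, and expose the $Z_i$, the $Y_j$ with $j\in S$, and $Y_{j_0}$. By \eqref{e:spread}, the $d+|S|$ basis vectors lie in $\Lambda$ with probability at most $(2/m)^{d+|S|}$. By $(*)$, at most $N^2$ primes $\ell$ are then possible. Each of them determines the lattice $U$ generated by $\ell\Lambda$ and the basis. On $F$ we have $U\subset\Lambda_\theta$, so we need only consider those $\ell$ with $\max_j\Pr(Y_j\in U)\le2\rho$. The $N-|S|$ unexposed columns must all lie in $U$. Using $2\rho\le4/m$, we obtain
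\[
\Pr(F)\le\sum_{S,j_0}N^2(2/m)^{d+|S|}(2\rho)^{N-|S|}\le4N^3\,2^N(4/m)^N(2\rho)^d .
\]
Thus $\Pr(B)\le4N^3\,8^Nm^{-N}(48/k)^d$. There are at most $m^N$ choices of $\theta'$ for each $m$, at most $e^{2aN}$ choices of $m$, and $O(N)$ choices of $\rho$. Since $8(48/k)^{1/2}e^{2a}<1/5$, the total is at most $e^{-N}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:torsion}]
We may assume that the $Y_j$ span $\Q^N$, that all elements of $\Gamma$ are dense, and that the event of Lemma~\ref{l:lift} does not occur. If $\Gamma$ has an element of order at least $e^{aN}$, then some multiple $\theta$ of it has either prime order $\ell\ge e^{aN}$, or order $m\in[e^{aN},e^{2aN}]$. We consider three cases.

\medskip\noindent\emph{Case 1: $\theta$ has prime order $\ell\ge e^{aN}$.}
Since $\ell\theta=0$ is spread, $\theta$ is not rich, and so $q(\theta)\le1.1e^{-aN}$. Choose $N-r$ columns that form a basis of the column space modulo $\ell$; here $r\ge1$. Choose one more column outside their rational span. By $(*)$, these columns leave at most $N^2$ choices for $\ell$. The other $r$ columns must lie in the span of the basis modulo $\ell$, which is annihilated by $\theta$. Conditioning as before, we bound the probability of this case by
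\[
N^2\sum_{r\ge1}(N+1)^{r+1}(1.1e^{-aN})^r=O(N^4e^{-aN}).
\]

\noindent\emph{Case 2: $\theta$ is spread and has order $m\in[e^{aN},e^{2aN}]$.}
By \eqref{e:spread}, the expected number of spread elements of order $m$ in $\Gamma$ is at most $m^N((1+1/N)/m)^{N+1}\le4/m$. If there is one such element, there are at least $\varphi(m)\ge\sqrt{m/2}$, where $\varphi$ is Euler's function. Summing over $m\ge e^{aN}$ gives the bound $O(e^{-aN/2})$.

\medskip\noindent\emph{Case 3: $\theta$ is not spread and has order at most $e^{2aN}$.}
Replace $\theta$ by a multiple that is not spread and has the least possible order $m$. For any prime $\ell\mid m$, the element $\ell\theta$ is spread. Hence $\theta$ is not rich, and $q(\theta)\le1.1/m$.

We count the candidates for $\theta$. Let $\xi$ be uniform in $(\frac1m\Z/\Z)^N$, and let $1\le t<m$. The variables $\sin^2(\pi t\xi_i)$ are independent, lie in $[0,1]$, and have mean $1/2$. Therefore
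\[
\Pr\big(s(t\xi)<N/20\big)\le e^{N/10}\,\E e^{-2s(t\xi)}\le\Big(e^{1/10}\,\frac{1+e^{-2}}2\Big)^N\le(2/3)^N .
\]
So at most $m^{N+1}(2/3)^N$ elements of order $m$ fail to be spread. This case has probability at most
\[
\sum_{m\le e^{2aN}}m^{N+1}(2/3)^N(1.1/m)^{N+1}\le1.1\,e^{2aN}(0.74)^N .
\]
All three bounds are exponentially small.
\end{proof}

\appendix
\section{Four background results}

\subsection{Anticoncentration}

\begin{lemma}[Odlyzko \cite{Odl}]\label{l:odl}
Let $X$ have $n$ independent coordinates in a field, each with atoms at most $p$. Then $X$ lies in a given affine subspace of dimension $d$ with probability at most $p^{n-d}$.
\end{lemma}

\begin{proof}
Condition on $d$ coordinates that determine the points of the subspace.
\end{proof}

The next lemma is the standard influence bound for monotone functions, together with the Erd\H os--Littlewood--Offord estimate that it implies.

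\begin{lemma}\label{l:infl}
Let $S=\xi_1+\dots+\xi_h$ be a sum of independent real random variables, and obtain $S^{(j)}$ by replacing $\xi_j$ with an independent copy $\xi_j'$. For any monotone $g:\mathbb R\to[0,1]$,
\[
\sum_j\E|g(S)-g(S^{(j)})|\le\sqrt h .
\]
Consequently, a sum of $h$ independent, finitely supported, $\kappa$-diffuse complex random variables has atoms at most $2/((1-\sqrt\kappa)\sqrt h)$.
\end{lemma}

\begin{proof}
Assume that $g$ is nondecreasing. Then $|g(S)-g(S^{(j)})|=(g(S)-g(S^{(j)}))\sgn(\xi_j-\xi_j')$. By symmetry, this has mean $2\E g(S)\psi_j$, where $\psi_j=\E(\sgn(\xi_j-\xi_j')\mid\xi_j)$. The $\psi_j$ are independent, centered, and bounded by $1$. So the sum equals $\E(2g(S)-1)\sum_j\psi_j$, which is at most $\sqrt h$.

For the second statement, multiply by a generic scalar and take real parts. Applying the first statement to the indicators of $[t,\infty)$ and $(t,\infty)$ gives
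\[
h(1-\sqrt\kappa)\Pr(S=t)\le\sum_j\Pr(S=t,\ S^{(j)}\neq t)\le2\sqrt h.\qedhere
\]
\end{proof}

\begin{lemma}\label{l:three}
A sum of at least three independent $\kappa$-diffuse complex random variables has atoms at most $\kappa_1:=\kappa\big(1-(1-\kappa)\kappa^2/160\big)^{1/2}$.
\end{lemma}

\begin{proof}
By conditioning, we may assume that there are three summands, with mass functions $f_1,f_2,f_3$. By Cauchy--Schwarz, it suffices to show that $\|f_1*f_2\|_2^2\le\kappa-(1-\kappa)\kappa^3/160$. This is clear if $\|f_2\|_2^2\le\kappa/2$.

Otherwise $f_2(x)>\kappa/2$ for some $x$. Let $b\ne0$ and $k=\lceil4/\kappa\rceil\le5/\kappa$. One of the distinct points $x+b,\dots,x+kb$ has mass at most $\kappa/4$. By Cauchy--Schwarz, $\|f_2-f_2(\cdot+b)\|_2^2\ge(\kappa/4)^2/k\ge\kappa^3/80$. Hence
\[
\langle f_2,f_2(\cdot+b)\rangle\le\kappa-\kappa^3/160 .
\]
Finally, $\|f_1*f_2\|_2^2$ is the mean of $\langle f_2,f_2(\cdot+b)\rangle$ when $b$ is the difference of two independent samples from $f_1$. This difference is nonzero with probability at least $1-\kappa$.
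\end{proof}

\subsection{Collinear triples}

We use the Szemer\'edi--Trotter theorem \cite{ST} over $\C$, due to T\'oth \cite{Toth} and Zahl \cite{Zahl}: for a finite set $P$ in the complex projective plane and $k\ge2$, the number of lines containing at least $k$ points of $P$ is $O(|P|^2/k^3+|P|/k)$. The next lemma is a weighted form of the usual consequence for collinear triples.

\begin{lemma}\label{l:st}
Let $0<\omega\le\min(1,\tau)$. Let $\nu$ be a finitely supported measure on the complex projective plane, with total mass at most $3$ and atoms at most $\omega$. Then the triples of distinct points that lie on a line of mass at most $\tau$ have $\nu^3$-measure
\[
O\big(\omega(1+\log(\tau/\omega))+\tau^2\big).
\]
\end{lemma}

\begin{proof}
Two distinct points determine their line, so lines of mass at most $8\omega$ contribute at most $72\omega$.

Form a random set $P$ by including each point $z$ independently with probability $\nu(z)/\omega$. Then $\E|P|=O(1/\omega)$ and $\E|P|^2=O(1/\omega^2)$. By Chebyshev's inequality, a line of mass at least $t\ge8\omega$ contains at least $t/(2\omega)$ points of $P$ with probability at least $1/2$. Hence there are $O(\omega/t^3+1/t)$ such lines. The lines with mass in $[t,2t)$ therefore contribute $O(\omega+t^2)$. Sum over dyadic values of $t$ up to $\tau$.
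\end{proof}

\end{document}
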